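\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Maj}{\mathrm{Maj}}

\title[Reverse isoperimetry and monotone formulas]{A reverse isoperimetric inequality on the Hamming cube and the monotone formula size of majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Khrapchenko's upper bound for the edge boundary of a subset of the Hamming cube is improved by an unbounded factor for all increasing sets. This proves the conjecture of Servedio and Tan that the average sensitivity of a monotone Boolean function is of smaller order than its maximal sensitivity. For monotone formulas the gain can be iterated. It follows that their shrinkage exponent is strictly larger than $2$, and that majority on $n$ bits requires monotone formulas of size $\Omega(n^{2+\varepsilon})$ for some $\varepsilon>0$. This improves the quadratic bound proved by Khrapchenko in 1971.
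\end{abstract}

\maketitle

\section{Introduction}
Consider a set $A\subset\{0,1\}^n$ with indicator function $f$. The sensitivity $s_f(x)$ counts the neighbors $y$ of $x$ with $f(y)\ne f(x)$, and $h_A=s_f\one_A$. Expectations refer to the uniform measure, $|A|=\E f$, and $\log$ is the natural logarithm. Put
\[ d_i=\E[f\mid x_i=1]-\E[f\mid x_i=0]. \]
If $A$ is increasing, then $\sum_i d_i=\E s_f=2\,\E h_A$ measures its edge boundary.

We call functions $W_1,\dots,W_n:\{0,1\}^n\to[0,\infty)$ a \emph{weighting} of $A$, or of $f$, if
\begin{equation}\label{eqn:weighting}
\sum_{i:\,x_i\ne y_i}W_i(x)W_i(y)\ge1\qquad\text{for all }x\in A,\ y\notin A.
\end{equation}
The \emph{load} of the weighting is $\max_x\sum_iW_i(x)$.

\begin{thm}\label{thm:main}
If $0<|A|<1$ and $A$ has a weighting of load at most $M$, then
\begin{equation}\label{eqn:main}
\sum_{i=1}^n|d_i|\le\frac{3M}{(\log 6M)^{1/3}}.
\end{equation}
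In particular, the right-hand side bounds $2\,\E h_A$ when $A$ is increasing.
\end{thm}

On a boundary edge $\{x,y\}$ in direction $i$, condition \eqref{eqn:weighting} gives
\begin{equation}\label{eqn:edge}
W_i(x)W_i(y)\ge1,\qquad\text{and so}\qquad W_i(x)+W_i(y)\ge2.
\end{equation}
Hence $M\ge1$ and $\E s_f\le M$. The latter is a form of Khrapchenko's inequality \cite{Khr71}, and it is an equality for the parity function with $W_i\equiv1$. Theorem~\ref{thm:main} says that, as $M\to\infty$, increasing sets miss this bound by an unbounded factor. Weightings, with a maximum in place of the sum in \eqref{eqn:weighting}, were introduced by Laplante, Lee and Szegedy \cite{LLS06}, who constructed them from certificates and from formulas.

Lower bounds for the boundary are much better understood. After work of Talagrand \cite{Tal93}, Kahn and Park \cite{KP20} and others, Durcik, Ivanisvili, Roos and Xie \cite{DIRX26} obtained the sharp inequality $\E\sqrt{h_A}\ge|A|\sqrt{\log_2(1/|A|)}$ for $|A|\le\frac12$. They cut the cube along one coordinate and verify a two-point inequality for a Bellman function of $|A|$. We take this scheme as our starting point and change it in two ways. The Bellman function also depends on $\E s_f^2$ and on the average weight. Moreover, no coordinate is chosen in advance. We pass to a subcube that is extremal for the desired inequality, where a two-point inequality holds in every direction, and then combine all the directions.

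\subsection*{Applications}
Servedio and Tan conjectured that $\E s_f=o(\max s_f)$ for monotone Boolean functions. The problem is recorded in O'Donnell's list \cite{OD12}. Theorem~\ref{thm:main} confirms it.

\begin{thm}\label{thm:ST}
Let $f:\{0,1\}^n\to\{0,1\}$ be increasing and nonconstant, and let $s=\max_xs_f(x)$. Then
\[ \E s_f\le\frac{3s}{(\log 6s)^{1/3}}. \]
\end{thm}

To see this, let $A=f^{-1}(1)$. For $x\in A$ choose a minimal element $x'\le x$ of $A$ and let $C(x)=\{i:x_i'=1\}$. For $y\notin A$ choose a maximal element $y'\ge y$ of $A^c$ and let $C(y)=\{i:y_i'=0\}$. These sets have $s_f(x')\le s$ and $s_f(y')\le s$ elements. Since $x'\not\le y'$, they have a common element $i$, and then $x_i=1$ and $y_i=0$. Thus $W_i(x)=\one_{\{i\in C(x)\}}$ is a weighting of load at most $s$, and Theorem~\ref{thm:main} applies.

Our main application is to formula size. A \emph{monotone formula} is a binary tree with gates $\wedge,\vee$ whose leaves are variables or constants. Its size is the number of leaves that are variables. For increasing $f$, let $L_+(f)$ be the least size of a monotone formula computing $f$. A \emph{De Morgan formula} may also use negations. Let $\Maj_n$ be the indicator function of $\{x:\sum_ix_i>n/2\}$.

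\begin{thm}\label{thm:majority}
There are absolute constants $c,\varepsilon>0$ such that for all $n\ge1$,
\[ L_+(\Maj_n)\ge c\,n^{2+\varepsilon}. \]
\end{thm}

Khrapchenko \cite{Khr71} proved a lower bound of order $n^2$, and Valiant \cite{Val84} an upper bound of order $n^{5.3}$. Radhakrishnan \cite{Rad97} improved the lower bound for small thresholds, and Boppana \cite{Bop89} showed that Valiant's amplification step is optimal among read-once monotone formulas. To our knowledge, no superquadratic lower bound was known for general monotone formulas computing majority.

Theorem~\ref{thm:majority} comes from a shrinkage estimate. A \emph{$t$-random restriction} $\rho$ leaves each variable free with probability $t$ and otherwise assigns it a uniformly random bit, independently of the other variables. We write $f_\rho$ for the resulting function of the free variables.

\begin{thm}\label{thm:shrinkage}
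There are absolute constants $\Gamma>2$ and $C$ such that for every increasing Boolean function $f$ and every $t\in(0,1]$, a $t$-random restriction satisfies
\begin{equation}\label{eqn:shrinkage}
\E_\rho L_+(f_\rho)\le C\,t^\Gamma L_+(f)+2.
\end{equation}
Moreover, $\E h_A\le C\,L_+(\one_A)^{1/\Gamma}$ for every increasing set $A$.
\end{thm}

For De Morgan formulas the shrinkage exponent is exactly $2$, by H\aa stad \cite{Has98} and, in sharp form, Tal \cite{Tal14}. Parity shows that both assertions of Theorem~\ref{thm:shrinkage} fail for such formulas. Paterson and Zwick \cite{PZ93} conjectured that the exponent for monotone formulas is $1/\log_2(\sqrt5-1)\approx3.27$. This value was established for read-once formulas by H\aa stad, Razborov and Yao \cite{HRY95}. We do not reach it: our $\Gamma-2$ is positive but extremely small.

The passage from Theorem~\ref{thm:main} to Theorem~\ref{thm:shrinkage} follows Tal's spectral proof of shrinkage \cite{Tal14}. The new input is \eqref{eqn:main}, whose logarithmic gain exceeds all the constant losses of that proof at one fixed value of $t$. Repeating the restriction then turns the gain into a power.

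\section{Preliminaries}

\subsection{Reduction to an inequality on subcubes}\label{sec:reduction}
Fix $A$, $f=\one_A$ and a weighting $(W_i)$. Let $Q$ be a subcube with set of free coordinates $N(Q)$, and write $\E_Q$ for the average over $Q$. Put
\[ \delta_i(x)=|f(x)-f(x\oplus e_i)|,\qquad s_Q=\sum_{i\in N(Q)}\delta_i. \]
For $i\in N(Q)$ define
\[ d_i(Q)=\E_Q[f\mid x_i=1]-\E_Q[f\mid x_i=0],\qquad \kappa_i(Q)=\E_QW_i. \]
We attach five numbers to $Q$:
\begin{gather*}
D=\sum_{i\in N(Q)}d_i(Q),\qquad K=\sum_{i\in N(Q)}\kappa_i(Q),\qquad P=\E_Qs_Q^2,\\
v=\E_Qf\,(1-\E_Qf),\qquad R=K+\sqrt{Pv}.
\end{gather*}

The first inequality below is a weighted version of a familiar consequence of the fact that certificates of opposite values intersect; compare \cite{BSW05}.

\begin{lemma}\label{lem:basic}
On every subcube $Q$,
\begin{equation}\label{eqn:overlap}
\sum_{i\in N(Q)}\kappa_i^2\ge4v
\end{equation}
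and
\begin{equation}\label{eqn:secondmoment}
D\le\E_Qs_Q\le2\sqrt{Pv}.
\end{equation}
In particular, $R\ge K\ge2\sqrt v\ge4v$.
\end{lemma}

\begin{proof}
Both claims are clear if $v=0$, so let $\mu=\E_Qf\in(0,1)$. Two points of $Q$ differ only in free coordinates. Averaging \eqref{eqn:weighting} over independent points $x,y\in Q$ therefore gives
\[ v\le\sum_{i\in N(Q)}\E_Q[W_i\one_A]\,\E_Q[W_i\one_{A^c}]\le\tfrac14\sum_{i\in N(Q)}\kappa_i^2. \]
Next, $d_i\le\E_Q\delta_i$, so $D\le\E_Qs_Q$. Each boundary edge has one endpoint in $A$ and one in $A^c$. Hence $\E_Q[s_Q\one_A]=\E_Q[s_Q\one_{A^c}]=\frac12\E_Qs_Q$. The Cauchy--Schwarz inequality on $A$ and on $A^c$ now yields
\[ P\ge\Big(\frac1\mu+\frac1{1-\mu}\Big)\frac{(\E_Qs_Q)^2}4=\frac{(\E_Qs_Q)^2}{4v}.\qedhere \]
\end{proof}

On the cone $R\ge4v\ge0$ we use the Bellman function
\[ B(R,v)=\frac{R}{(\log(R/v))^{1/3}}\quad(v>0),\qquad B(R,0)=0. \]
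It is nondecreasing in each variable (see \S\ref{sec:B}). The following is proved in \S\ref{sec:proof}.

\begin{prop}\label{prop:subcube}
On every subcube, $D\le2B(R,v)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reflecting some coordinates, in both $A$ and its weighting, we may assume that all $d_i\ge0$. Take $Q=\{0,1\}^n$. Then $K\le M$ and $v\le\frac14$. By \eqref{eqn:edge} and the Cauchy--Schwarz inequality,
\begin{align*}
P=\sum_i\E[\delta_is_f]&\le\sum_i\E\Big[s_f(x)\sqrt{W_i(x)W_i(x\oplus e_i)}\Big]\\
&\le\Big(\E\Big[s_f^2\sum_iW_i\Big]\Big)^{1/2}\Big(\sum_i\E W_i\Big)^{1/2}\le M\sqrt P.
\end{align*}
Thus $P\le M^2$ and $R\le\frac32M$. Proposition~\ref{prop:subcube} gives $D\le2B(\frac32M,\frac14)$, which is \eqref{eqn:main}.
\end{proof}

\begin{rem}
We do not know whether the logarithm in Theorem~\ref{thm:ST} can be replaced by a small power of $s$. There are monotone functions with $\E s_f$ of order about $s^{0.61}$; see \cite{OS07,OD12}.
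\end{rem}

\subsection{\texorpdfstring{Properties of the function $B$}{Properties of the function B}}\label{sec:B}
For $v>0$ we have $B(R,v)=v\varphi(z)$, where $z=R/v\ge4$ and $\varphi(z)=z(\log z)^{-1/3}$. Let $u=\log z$ and note that $u\ge\log4>\frac43$. Differentiation gives
\begin{equation}\label{eqn:partials}
B_R=\varphi'(z)=u^{-1/3}\Big(1-\frac1{3u}\Big)>0,\qquad
B_v=\varphi(z)-z\varphi'(z)=\frac{z}{3u^{4/3}}>0,
\end{equation}
and
\[ z\varphi''(z)=-\frac1{3u^{4/3}}\Big(1-\frac4{3u}\Big)<0. \]
So $\varphi$ is concave on $[4,\infty)$ and lies below its tangent at $z$. With the partial derivatives evaluated at $(R,v)$, this means that
\begin{equation}\label{eqn:tangent}
B(R',v')\le B_R\,R'+B_v\,v'\qquad\text{for all }R'\ge4v'\ge0,
\end{equation}
with equality at $(R',v')=(R,v)$. When $v'=0$, the inequality holds because its left-hand side vanishes.

\subsection{Properties of formulas}
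We need two known facts, and include their proofs. The first is essentially in \cite{LLS06}.

\begin{lemma}\label{lem:formula}
A function computed by a De Morgan formula of size $L$ has a weighting of load at most $\sqrt L$.
\end{lemma}

\begin{proof}
We use induction on the formula. For a constant take all weights zero. For the variable $x_i$ take $W_i\equiv1$ and the other weights zero. A weighting of $f$ is also a weighting of $1-f$, so it remains to treat $f=g\vee h$, where the subformulas have sizes $L_1,L_2\ge1$. (A constant subformula can be eliminated.)

Condition \eqref{eqn:weighting} is unchanged if the weights are multiplied by a positive number on $A$ and divided by it on $A^c$. Thus $g$ has a weighting $W^g$ with $\sum_iW^g_i\le1$ where $g=1$, and $\sum_iW_i^g\le L_1$ where $g=0$. Choose $W^h$ in the same way. Define
\[ W_i=\begin{cases}W_i^g&\text{where }g=1,\\ W_i^h&\text{where }g=0,\ h=1,\\ W_i^g+W_i^h&\text{where }g=h=0.\end{cases} \]
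This is a weighting of $f$. Its sum is at most $1$ where $f=1$, and at most $L_1+L_2$ where $f=0$. One more rescaling makes the load at most $\sqrt{L_1+L_2}$.
\end{proof}

Together with Theorem~\ref{thm:main}, this shows that for $\ell\ge2$ and every increasing $g$,
\begin{equation}\label{eqn:formulagain}
L_+(g)\le\ell\quad\Longrightarrow\quad\E s_g\le\frac{4\sqrt\ell}{(\log\ell)^{1/3}}.
\end{equation}

The second fact is a monotone version of the decomposition used by Impagliazzo, Meka and Zuckerman \cite{IMZ12} and by Tal \cite{Tal14}.

\begin{lemma}\label{lem:decomposition}
Let $\ell\ge2$ be even and let $f$ be increasing with $L=L_+(f)\ge\ell$. There are increasing functions $g_1,\dots,g_m$, with $m\le14L/\ell$ and $L_+(g_j)\le\ell$, such that for every restriction $\rho$,
\[ L_+(f_\rho)\le\sum_{j=1}^mL_+((g_j)_\rho). \]
\end{lemma}

\begin{proof}
Put $k=\ell/2$ and take an optimal monotone formula for $f$ without constant leaves. Call a node \emph{heavy} if its subformula has size greater than $k$, and \emph{light} otherwise. The heavy nodes form a tree containing the root.

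The heavy nodes with no heavy child carry disjoint subformulas, each of size in $(k,2k]$. There are at most $L/k$ of them, and hence at most $L/k$ nodes with two heavy children. Every other heavy node has one heavy and one light child. These nodes form maximal paths, each lying directly above a node of one of the first two kinds. So there are at most $2L/k$ such paths.

Move along each path and end a segment as soon as the light subformulas attached to it have total size greater than $k$. The last segment of a path may fall short of this. We obtain at most $L/k+2L/k$ segments, and the light subformulas attached to any one of them have total size at most $2k$.

A segment computes an increasing function $H(x,z)$, where $z$ is the value entering it from the heavy node below. Replace the segment by
\[ H(x,0)\vee\big(H(x,1)\wedge z\big), \]
which has the same value and uses $z$ once. Both $H(\cdot,0)$ and $H(\cdot,1)$ have monotone formulas of size at most $2k=\ell$. Let the $g_j$ be all these functions, together with the functions at the heavy nodes with no heavy child. The list has at most $7L/k$ entries, and $f$ is now expressed by a monotone formula in which each entry occurs once. Substituting optimal formulas for the $(g_j)_\rho$ proves the lemma.
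\end{proof}

\subsection{Polynomial degree}
Write $g=\sum_S\widehat g(S)\chi_S$ with $\chi_S(x)=\prod_{i\in S}(1-2x_i)$, and let $\deg g$ be the degree of this polynomial. For $\{0,1\}$-valued $g$, Parseval's identity gives
\[ \sum_S\widehat g(S)^2\le1,\qquad \E s_g=4\sum_S|S|\,\widehat g(S)^2. \]

\begin{lemma}\label{lem:degree}
Let $g$ be an increasing Boolean function of degree $d\ge1$. Then
\[ \sum_{|S|=d}\widehat g(S)^2\ge4^{-d}\qquad\text{and}\qquad L_+(g)\le16^d. \]
\end{lemma}

\begin{proof}
The coefficient of the monomial $\prod_{i\in T}x_i$ in $g$ is the integer
\[ a_T=\sum_{U\subset T}(-1)^{|T\setminus U|}g(\one_U), \]
and it vanishes for $|T|>d$. Hence every $\widehat g(S)$ is an integer multiple of $2^{-d}$. This proves the first claim, and shows that at most $4^d$ Fourier coefficients are nonzero. Each corresponding character contains at most $2^d$ monomials, so at most $8^d$ of the $a_T$ are nonzero. If $\one_T$ is a minimal element of $g^{-1}(1)$, then $a_T=1$. Thus $g$ is a disjunction of at most $8^d$ conjunctions of at most $d$ variables each, and $L_+(g)\le d\,8^d\le16^d$.
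\end{proof}

The only substantial result that we use without proof is the following.

\begin{thm}[{\cite{Rei11,BBCMW01}}]\label{thm:approx}
There is an absolute constant $C_0\ge1$ with the following property. If $g:\{0,1\}^n\to\{0,1\}$ has a De Morgan formula of size at most $\ell$ and $k\ge1$ is an integer, then there is a real polynomial $q$ of degree at most $C_0k\sqrt\ell$ with $|g-q|\le2^{-k}$ on $\{0,1\}^n$.
\end{thm}

Indeed, by Reichardt \cite{Rei11} such a formula can be evaluated with bounded error using $O(\sqrt\ell)$ quantum queries. Taking the majority of $O(k)$ runs reduces the error to $2^{-k}$. By \cite{BBCMW01}, the acceptance probability is a polynomial whose degree is at most twice the number of queries.

It follows that $\sum_{|S|>C_0k\sqrt\ell}\widehat g(S)^2\le4^{-k}$ for every integer $k\ge0$. Therefore
\begin{equation}\label{eqn:tail}
\sum_{S\ne\emptyset}\widehat g(S)^2\exp\Big(\frac{|S|}{C_0\sqrt\ell}\Big)\le\sum_{k\ge0}4^{-k}e^{k+1}<9.
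\end{equation}

\section{Proof of the inequality on subcubes}\label{sec:proof}
We now prove Proposition~\ref{prop:subcube}. On a subcube with $v=0$ we have $D=B(R,v)=0$. Let $\lambda$ be the largest value of $D/B(R,v)$ over the finitely many subcubes with $v>0$. Then
\begin{equation}\label{eqn:extremal}
D\le\lambda B(R,v)\qquad\text{on every subcube.}
\end{equation}
We must show that $\lambda\le2$, and may assume that $\lambda>0$. Fix a subcube $Q$ attaining the maximum. From now on all quantities refer to $Q$, and all sums run over $N(Q)$. Note that $D,P,v>0$. Put
\[ u=\log(R/v),\qquad\sigma=\lambda B_R(R,v)>0. \]
Since $D=\lambda Ru^{-1/3}$, formula \eqref{eqn:partials} gives
\begin{equation}\label{eqn:sigmaR}
\sigma R=\Big(1-\frac1{3u}\Big)D.
\end{equation}

\subsection{The two-point inequalities}
Fix $i\in N(Q)$ and cut $Q$ into two halves according to the value of $x_i$. A bar will denote the average of a quantity over these two subcubes. On both halves the sensitivity in the remaining free directions is $s_Q-\delta_i$. Consequently
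\[ \overline D=D-d_i,\qquad\overline K=K-\kappa_i,\qquad\overline v=v-\tfrac14d_i^2,\qquad\overline P=P-p_i, \]
where $p_i=\E_Q[\delta_i(2s_Q-1)]\ge0$. For any $P',v'\ge0$,
\[ \sqrt{P'v'}\le\tfrac12\sqrt{v/P}\;P'+\tfrac12\sqrt{P/v}\;v'. \]
Applying this on each half gives $\overline R\le R-r_i$, with
\begin{equation}\label{eqn:ri}
r_i=\kappa_i+\tfrac12\sqrt{v/P}\;p_i+\tfrac18\sqrt{P/v}\;d_i^2.
\end{equation}
Now use \eqref{eqn:extremal} and \eqref{eqn:tangent} on each half. Since $B_R,B_v>0$ and $\overline v\le v$,
\[ D-d_i\le\lambda\big(B_R\overline R+B_v\overline v\big)\le\lambda B(R,v)-\sigma r_i=D-\sigma r_i. \]
We have shown that
\begin{equation}\label{eqn:twopoint}
d_i\ge\sigma r_i\qquad\text{for every }i\in N(Q).
\end{equation}

\subsection{Combining the directions}
We use \eqref{eqn:twopoint} twice. First, it gives $d_i\ge\sigma\kappa_i\ge0$, so by \eqref{eqn:overlap},
\begin{equation}\label{eqn:levelone}
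\sum_id_i^2\ge4\sigma^2v.
\end{equation}
Since $\sum_ip_i=2P-\E_Qs_Q$, summing \eqref{eqn:ri} and applying \eqref{eqn:secondmoment} and \eqref{eqn:levelone} yields
\begin{align*}
\sum_ir_i&=R-\tfrac12\sqrt{v/P}\;\E_Qs_Q+\tfrac18\sqrt{P/v}\,\sum_id_i^2\\
&\ge R-v+\tfrac12\sigma^2\sqrt{Pv}\ \ge\ R-v+\tfrac14\sigma^2D.
\end{align*}
Second, we sum \eqref{eqn:twopoint} over $i$. With $v=e^{-u}R$ and \eqref{eqn:sigmaR}, this gives
\[ D\ge\sigma(R-v)+\tfrac14\sigma^3D=\Big(1-\frac1{3u}\Big)(1-e^{-u})D+\tfrac14\sigma^3D. \]
Divide by $D$ and use $ue^{-u}\le1/e$ to obtain
\[ \tfrac14\sigma^3\le\frac1{3u}+e^{-u}\le\Big(\frac13+\frac1e\Big)\frac1u<\frac3{4u}. \]
Finally, \eqref{eqn:partials} and $u>\frac43$ show that
\[ \lambda=\frac{\sigma u^{1/3}}{1-\frac1{3u}}\le\tfrac43\cdot3^{1/3}<2. \]
This proves Proposition~\ref{prop:subcube}, and with it Theorems~\ref{thm:main} and~\ref{thm:ST}.

\section{Proof of the shrinkage estimate}\label{sec:shrinkage}
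We turn to Theorem~\ref{thm:shrinkage}. Let $\ell\ge4$ be an even integer, to be fixed below, and set
\[ \theta=\frac{2^{-14}}{9C_0},\qquad t_0=\frac{\theta}{\sqrt\ell}. \]
Note that $\theta$ does not depend on $\ell$. In the first two steps $\rho$ is a $t_0$-random restriction, with set of free variables $N$.

\subsection{Small formulas}
We claim that every increasing $g$ with $L_+(g)\le\ell$ satisfies
\begin{equation}\label{eqn:small}
\E_\rho L_+(g_\rho)\le(\log\ell)^{-1/6}.
\end{equation}
For $d\ge1$ let
\[ w_d=\E_\rho\sum_{|T|=d}\widehat{g_\rho}(T)^2=\sum_S\widehat g(S)^2\,\Prob(|S\cap N|=d). \]
The second equality is Parseval's identity in the fixed variables. We estimate $w_d$ in two ways. On the one hand,
\[ \Prob(|S\cap N|=d)\le\frac{(t_0|S|)^d}{d!}\le(C_0\theta)^d\exp\Big(\frac{|S|}{C_0\sqrt\ell}\Big), \]
so \eqref{eqn:tail} gives $w_d\le9(C_0\theta)^d\le2^{-14d}$. On the other hand, $\Prob(|S\cap N|=d)\le t_0|S|$, so \eqref{eqn:formulagain} gives
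\[ w_d\le\tfrac14t_0\,\E s_g\le(\log\ell)^{-1/3}. \]
The geometric mean of these bounds is $2^{-7d}(\log\ell)^{-1/6}$.

By Lemma~\ref{lem:degree}, $\Prob(\deg g_\rho=d)\le4^dw_d$, and on this event $L_+(g_\rho)\le16^d$. Constant functions have size zero. Hence
\[ \E_\rho L_+(g_\rho)\le\sum_{d\ge1}64^dw_d\le(\log\ell)^{-1/6}\sum_{d\ge1}2^{-d}, \]
which is \eqref{eqn:small}.

\subsection{Large formulas}
If $L_+(f)\ge\ell$, then Lemma~\ref{lem:decomposition} and \eqref{eqn:small} give
\[ \E_\rho L_+(f_\rho)\le\frac{14\,L_+(f)}{\ell\,(\log\ell)^{1/6}}=\frac{14}{\theta^2(\log\ell)^{1/6}}\;t_0^2\,L_+(f). \]
Now fix $\ell$ so large that the last fraction is at most $\frac12$. Then $t_0\in(0,1)$ is an absolute constant. Define
\[ \Gamma=2+\frac{\log2}{\log(1/t_0)}>2,\qquad\text{so that}\quad t_0^\Gamma=\tfrac12t_0^2. \]
Using \eqref{eqn:small} directly when $L_+(f)<\ell$, we conclude that every increasing $f$ satisfies
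\begin{equation}\label{eqn:onestep}
\E_\rho L_+(f_\rho)\le t_0^\Gamma L_+(f)+1.
\end{equation}

\subsection{Iteration}
Restrictions of increasing functions are increasing. Also, a $t$-random restriction followed by an independent $t'$-random restriction is a $tt'$-random restriction. Applying \eqref{eqn:onestep} $k$ times, we see that the expected size after a $t_0^k$-random restriction is at most
\[ t_0^{k\Gamma}L_+(f)+\sum_{j=0}^{k-1}t_0^{j\Gamma}\le t_0^{k\Gamma}L_+(f)+2. \]
Given $t\in(0,1]$, choose $k\ge0$ with $t_0^{k+1}<t\le t_0^k$. A further restriction cannot increase $L_+$, so a $t$-random restriction satisfies
\[ \E_\rho L_+(f_\rho)\le t_0^{-\Gamma}\,t^\Gamma L_+(f)+2. \]
This proves \eqref{eqn:shrinkage}.

For the last assertion, let $f=\one_A$ be nonconstant and take $t=L_+(f)^{-1/\Gamma}$. The function $f_\rho$ depends on at most $L_+(f_\rho)$ variables, and therefore
\[ 2t\,\E h_A=t\,\E s_f=\E_\rho\E s_{f_\rho}\le\E_\rho L_+(f_\rho)\le t_0^{-\Gamma}+2. \]
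Thus Theorem~\ref{thm:shrinkage} holds with $C=t_0^{-\Gamma}+2$.

\section{Proof of the lower bound for majority}\label{sec:majority}
We first recall Khrapchenko's bound
\begin{equation}\label{eqn:khrapchenko}
L_+(\Maj_r)\ge\tfrac14(r+1)^2\qquad\text{for odd }r.
\end{equation}
The two middle layers of $\{0,1\}^r$ have the same size, and each of their points lies on $\frac{r+1}2$ boundary edges of $\Maj_r$. Summing \eqref{eqn:edge} over these edges shows that every weighting has load at least $\frac{r+1}2$. Lemma~\ref{lem:formula} then gives \eqref{eqn:khrapchenko}.

In Theorem~\ref{thm:majority} we may assume that $n$ is large. We may also assume that $n$ is odd, since for even $n$, setting one variable of $\Maj_n$ to $1$ gives $\Maj_{n-1}$.

Apply a $t$-random restriction with $t=8/\sqrt n$. Let $m$ be the number of free variables, and let $Z$ be the number of variables set to $1$ minus the number set to $0$. Then $m$ is binomial with mean $8\sqrt n$, and $\E_\rho Z^2\le n$. By Chebyshev's inequality, for large $n$ the event
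\[ m\ge7\sqrt n,\qquad|Z|\le2\sqrt n \]
has probability at least $\frac12$. On this event we can fix $|Z|$ further variables so that equally many variables are set to $0$ and to $1$. The remaining function is $\Maj_r$, where $r=m-|Z|\ge5\sqrt n$ is odd. By \eqref{eqn:khrapchenko} and \eqref{eqn:shrinkage},
\[ \frac{25n}8\le\E_\rho L_+\big((\Maj_n)_\rho\big)\le C\,8^\Gamma n^{-\Gamma/2}L_+(\Maj_n)+2. \]
Hence $L_+(\Maj_n)\ge c\,n^{1+\Gamma/2}$ for an absolute constant $c>0$. This proves Theorem~\ref{thm:majority} with $\varepsilon=\frac\Gamma2-1>0$.

\end{document}
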